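\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathscr F}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Non-uniqueness in law for the stochastic heat equation with non-degenerate multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
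\maketitle

\begin{abstract}
A scalar stochastic differential equation whose diffusion coefficient is measurable and lies between two positive constants has a unique solution in law. We show that this fails for the stochastic heat equation with space-time white noise. Counterexamples are given for coefficients $\sigma(t,X(t,x))$, for coefficients $\sigma(x,X(t,x))$, and for an autonomous diagonal system of two equations. The coefficient is smooth outside a compact set which every solution avoids almost everywhere. Nevertheless, the variances of two solutions with the same initial condition can differ by any prescribed factor. For the two scalar equations uniqueness fails from every bounded initial condition. The proofs combine a second-order homogenisation formula for oscillating noise coefficients with a comparison theorem.
\end{abstract}

\section{Introduction}

We ask whether non-degeneracy of the noise suffices to determine the law of a solution to the stochastic heat equation
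\begin{equation}\label{SPDE}
\begin{cases}
dX(t)=\vartheta\Delta X(t)\,dt+\sigma(\zeta(t),X(t))\,dW(t),& 0<t\le T,\\
X(0)=X_0,\\
X(t)|_{\partial\Lambda}=0,&0<t\le T.
\end{cases}
\end{equation}
The domain $\Lambda$ is a bounded open interval, $\vartheta>0$, and $dW/dt$ is space-time white noise. The Borel function $\sigma:\R^2\to[\underline\sigma,\overline\sigma]\subseteq(0,\infty)$ acts pointwise. Its first argument $\zeta(t,x)$ is the time $t$, the position $x$, or the solution of a second heat equation with additive noise.

Uniqueness in law is what turns such an equation into a statistical model. Jan\'ak and Rei\ss\ \cite{JR} estimate $\vartheta$ from local measurements for a merely continuous coefficient $\sigma(X)$, which for their multiplicative noise estimator is bounded away from zero. They have to assume that the equation is well posed, and they point out in their Example 3.7 that this was only partly understood beyond the Lipschitz case.

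Pathwise uniqueness holds for coefficients that are H\"older continuous in the solution with exponent greater than $3/4$, by Mytnik and Perkins \cite{MP}, and with exponent $3/4$, by Li, Xiong and Yang \cite{LXY}. For $\sigma(X)=|X|^\alpha$ with $0<\alpha<3/4$ even uniqueness in law fails \cite{BMP,MMP}. These examples depend on the zero of $\sigma$. For non-degenerate coefficients, Han proved uniqueness in law first above the exponent $3/4$ \cite{H1}, then below it \cite{H2}, and recently for the scalar equation with any positive H\"older exponent \cite{H3}.

It is then natural to expect that no regularity is needed at all. For a uniformly elliptic stochastic differential equation, measurability suffices in dimension one, also for time-dependent coefficients, and in dimension two for autonomous coefficients, see \cite{Kr} and Exercises 7.3.3 and 7.3.4 in \cite{SV}. The counterexamples of Nadirashvili \cite{Na} and Safonov \cite{Sa} in dimension three and higher use the freedom to choose a diffusion matrix as a function of all coordinates. In \eqref{SPDE} the noise at each site depends only on the value of the solution at that site, and the one-dimensional comparison principle survives.

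We prove that uniqueness in law nevertheless fails, for each of the three choices of $\zeta$. To our knowledge, these are the first such examples with a non-degenerate coefficient acting pointwise. The function $\sigma(v,\cdot)$ is even smooth and globally Lipschitz for all $v$ outside a compact null set.

The proof studies the effective noise level produced by a rapidly oscillating $\sigma^2$. Oscillations in $\zeta$ are averaged arithmetically. Small oscillations in $X$ are averaged by a power mean with a negative exponent. When both occur on matching scales, the effective level can grow faster than linearly in the microscopic level. Thus a given ratio between two noise levels can be produced from a smaller ratio on a finer scale. With the first two rules we spend this surplus to make the two coefficients agree for half of the remaining values of $\zeta$, while keeping the ellipticity bounds fixed. Repeating this leaves a single coefficient with two solutions. The idea of obtaining non-uniqueness by iterating over ever finer scales goes back to \cite{Na,Sa}. The amplification used here is specific to the heat equation.

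Section \ref{sec:model} fixes the setting. Section \ref{sec:main} contains the main theorem and the homogenisation results behind it, and Section \ref{sec:proofs} their proofs. Errors on different scales are prevented from building up by a comparison theorem of the type found by Cox, Fleischmann and Greven \cite{CFG}. The version we need is proved in Section \ref{sec:comparison}.

\section{The model}\label{sec:model}

\subsection{Notations}

We write $a\lesssim b$ for $a\le Cb$ with a constant $C$, and $N$ for a standard normal random variable. The scalar product and norm of $L^2(\Lambda)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. For a function $f$ on $\T=\R/2\pi\mathbb Z$, its mean is $\av f$ and its Fourier coefficients are $\hat f_k$. Arguments of noise coefficients are written $\xi=(v,u)\in\R^2$, with $\pr\xi=v$. Lebesgue measure is $|\cdot|$.

Points of $\HH=(0,\infty)\times\R$ are written $z=(s,y)$. Let $p(z)=p_s(y)=(4\pi s)^{-1/2}e^{-y^2/(4s)}$ for $s>0$, and $p(z)=0$ for $s\le0$. For bounded measurable $g$ put
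\[
D_g(z)=\int_\HH\big(p(z')-p(z'-z)\big)^2g(z')\,dz',\qquad D=D_1 .
\]
We shall use the identities
\begin{equation}\label{kernel}
\int_\R p_s(y)^2h(y)\,dy=\frac{\E h(\sqrt sN)}{\sqrt{8\pi s}},\qquad D(s,y)=\tfrac12\E|y+\sqrt{2s}N|.
\end{equation}
The second holds because the semigroup property gives $D(s,y)=\int_0^\infty(p_r(0)-p_r(y))\,dr+\int_0^sp_r(y)\,dr$, where the first integral equals $|y|/2$.

\subsection{The stochastic heat equation}

Let $S(t)$ be the semigroup generated by $\vartheta\Delta$ with Dirichlet conditions, and $e_1\ge0,e_2,\dots$ its orthonormal eigenfunctions. We treat three cases together:
\begin{itemize}
\item[(T)] $\zeta(t,x)=t$;
\item[(S)] $\zeta(t,x)=x$;
\item[(A)] $\zeta=V$, where $dV=\vartheta\Delta V\,dt+dW'$, $V(0)=0$, $V|_{\partial\Lambda}=0$, and the cylindrical Brownian motion $W'$ is independent of $W$.
\end{itemize}
In case (A) the pair $(V,X)$ solves an autonomous system with the uniformly elliptic noise matrix $\operatorname{diag}(1,\sigma(V,X))$.

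Let $X_0\in L^\infty(\Lambda)$ be deterministic. A \emph{weak solution} of \eqref{SPDE} consists of a stochastic basis with a cylindrical Brownian motion $W$ (a pair $(W,W')$ in case (A)) and an adapted field $X$, continuous on $(0,T]\times\bar\Lambda$, such that
\[
X(t)=S(t)X_0+\int_0^tS(t-s)\sigma(\zeta(s),X(s))\,dW(s).
\]
An affine change of $t$, $x$ and $v$ only multiplies $\sigma$ by a constant. We therefore assume from now on that $\vartheta=1$ and $\Lambda=(0,\pi)$.

\subsection{It\^o fields and their noise level}

In the construction it is convenient to regard the whole field $\zeta$ as known at time zero.

\begin{definition}
Take a stochastic basis with a cylindrical Brownian motion $W$ and an $\F_0$-measurable copy of $\zeta$. An \emph{It\^o field} with initial time $t_0\in\{0,T/2\}$, initial value $X_0\in L^\infty(\Lambda)$ and \emph{intensity} $q$ is a field
\[
Y(t)=S(t-t_0)X_0+\bar Y(t),\qquad \bar Y(t)=\int_{t_0}^tS(t-s)\sqrt{q(s)}\,dW(s),
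\]
where $q(t,x)$ is predictable and lies between two positive constants. Its \emph{noise level} is
\begin{equation}\label{Phi}
\Phi(Y)=\frac{\Var\langle Y(T),e_1\rangle}{\int_{t_0}^Te^{-2(T-t)}dt}
=\frac{\int_{t_0}^T\int_\Lambda e^{-2(T-t)}e_1(x)^2\,\E q(t,x)\,dx\,dt}{\int_{t_0}^Te^{-2(T-t)}dt}.
\end{equation}
\end{definition}

Standard estimates \cite[Chapter 3]{Wa} give, for every $k\ge2$,
\begin{equation}\label{Hoelder}
\|\bar Y(t,x)-\bar Y(t',x')\|_{L^k(\PP)}\lesssim|t-t'|^{1/4}+|x-x'|^{1/2},
\end{equation}
with a constant depending only on $k$, $T$ and the upper bound for $q$.

We call a sequence of It\^o fields $Y_n$ \emph{bounded} if the initial times agree, the initial values are bounded in $L^\infty$, and all intensities $q_n$ lie between the same two positive constants. An It\^o field $Y$ is a \emph{limit point} if, along a subsequence, the initial values converge weakly-$*$ to that of $Y$ and $(\zeta,\bar Y_n,q_n)\to(\zeta,\bar Y,q)$ in law. The first two components carry the uniform topology and the third the weak-$*$ topology. We write $Z_n=(\zeta,Y_n)$ and $Z=(\zeta,Y)$.

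A function $b:\R^2\to(0,\infty)$ is \emph{regular} if $\inf b>0$ and $b$ is smooth and bounded together with all its derivatives. The equation with $\sigma=\sqrt b$ then has a unique strong solution $X^b$, which is an It\^o field with intensity $b(\zeta,X^b)$. For a given $B>0$ put
\[
\Phi_*(b)=\inf\Phi(X^b),\qquad\Phi^*(b)=\sup\Phi(X^b),
\]
where $t_0\in\{0,T/2\}$ and $\|X_0\|_\infty\le B$ vary. For constant $b$ both numbers equal $b$.

\section{Oscillating coefficients and main results}\label{sec:main}

\subsection{Failure of uniqueness in law}

\begin{theorem}\label{thm:main}
Consider any of the cases (T), (S), (A), and let $K>1$ and $B>0$. There are constants $0<\underline\sigma<\overline\sigma<\infty$, a compact set $\Sigma\subseteq\R^2$ with $|\pr\Sigma|=0$, and a Borel function $\sigma:\R^2\to[\underline\sigma,\overline\sigma]$, smooth outside $\Sigma$ and constant outside a bounded set, with the following properties.
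\begin{itemize}
\item[(i)] For every $X_0$ with $\|X_0\|_\infty\le B$, equation \eqref{SPDE} has weak solutions $X^+$ and $X^-$ with
\[
\Var\langle X^+(T),e_1\rangle>K\,\Var\langle X^-(T),e_1\rangle .
\]
\item[(ii)] In cases (T) and (S), uniqueness in law fails for every $X_0\in L^\infty(\Lambda)$.
\end{itemize}
The solutions in (i) are limits in law of strong solutions for smooth coefficients $\sigma_j^\pm:\R^2\to[\underline\sigma,\overline\sigma]$, which agree with $\sigma$ outside compact sets decreasing to $\Sigma$.
\end{theorem}

\begin{proof}
See Section \ref{sec:final}.
\end{proof}

Almost surely, $\zeta(t,x)\notin\pr\Sigma$ for almost all $(t,x)$. The values of $\sigma$ on $\Sigma$ are therefore irrelevant for the equation. Still, the way in which $\sigma$ is smoothed near $\Sigma$ decides which solution is obtained. In particular, the triple $(\vartheta,\sigma,X_0)$ does not specify a statistical model.

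\begin{remark}
The ratio $\overline\sigma/\underline\sigma$ given by the proof depends on $K$ and is not explicit. The theorem does not settle the case of a single equation with a measurable coefficient $\sigma(X)$ depending on the solution alone. The amplification in Proposition \ref{prop:rules}(iii) below needs the second argument.
\end{remark}

\subsection{The effective noise level}

A solution moves by $n^{-1}$ over times $n^{-4}$ and distances $n^{-2}$. On this scale $\zeta$ moves by $n^{-\nu}$, where $\nu=4,2,1$ in the cases (T), (S), (A), respectively.

\begin{definition}
Let $Q\ge1$ and $0\le\eps\le1/(2Q)$. A \emph{pattern} with parameters $(Q,\eps)$ is a function
\[
A(\xi,r,w)=a(\xi,r)\big(1+\eps f(\xi,w)\big),\qquad\xi\in\R^2,\ r,w\in\T,
\]
where $a,f$ are smooth, $Q^{-1}\le a\le Q$, $\av f(\xi,\cdot)=0$ and $|\partial_w^kf|\le Q$ for $0\le k\le4$. It generates the oscillating coefficients
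\[
A_n(v,u)=A\big((v,u),n^\nu v,nu\big).
\]
\end{definition}

Seen backwards in time from a typical point, the fast variable $n^\nu\zeta$ looks like $R^\circ(z)=\Theta+\zeta^\circ(z)$. Here $\Theta$ is uniform on $\T$, and in the three cases
\[
\zeta^\circ(z)=-s,\qquad\zeta^\circ(z)=y,\qquad\zeta^\circ(z)=\int_\HH\big(p(z'-z)-p(z')\big)W^\circ(dz'),
\]
with a white noise $W^\circ$ independent of $\Theta$. For a continuous map $R:\bar\HH\to\T$ put $g=a(\xi,R(\cdot))$ and
\begin{equation}\label{Psi}
\Psi(\xi,R)=g(0)\Big(1-\frac{\eps^2}2\sum_{k\ne0}k^2|\hat f_k(\xi)|^2\int_\HH p^2g\,e^{-k^2D_g/2}\,dz\Big).
\end{equation}
Note that $|\hat f_k|\le Qk^{-4}$ and, by \eqref{kernel}, $D_g(s,y)\ge Q^{-1}\sqrt{s/(2\pi)}$. Hence $\Psi$ is bounded, continuous in $R$ under locally uniform convergence, and continuous in $\xi$ uniformly in $R$. The \emph{effective value} of the pattern is
\[
\bar A(\xi)=\E\Psi(\xi,R^\circ).
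\]

\begin{theorem}\label{thm:hom}
For every $Q$ there is a function $\tau_Q\ge0$ with $\tau_Q(\eps)\to0$ as $\eps\to0$ such that the following holds. Let $A$ be a pattern with parameters $(Q,\eps)$ and let $O\subseteq\R^2$ be open. Let $(Y_n)$ be a bounded sequence of It\^o fields with $q_n=A_n(Z_n)$ on $\{Z_n\in O\}$. Then every limit point satisfies
\[
|q-\bar A(Z)|\le\eps^2\tau_Q(\eps)\qquad\text{almost everywhere on }\{Z\in O\}.
\]
\end{theorem}

\begin{proof}
See Section \ref{sec:hom}.
\end{proof}

It is essential that $\tau_Q$ depends neither on the bounds for the sequence $(Y_n)$ nor on how fast $A$ varies in $\xi$. This allows us to use the same $\eps$ on infinitely many scales.

\subsection{Three averaging rules}

\begin{proposition}\label{prop:rules}
Let $A$ be a pattern with parameters $(Q,\eps)$.
\begin{itemize}
\item[(i)] If $\eps=0$, then $\bar A(\xi)=\av a(\xi,\cdot)$.
\item[(ii)] The constant $I_0=\int_\HH p^2e^{-D/2}dz$ satisfies $\gamma:=I_0-1\ge2/\sqrt3-1>0$. If $a$ does not depend on $r$, then
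\[
\bar A(\xi)=\big(\av_wA(\xi,w)^{-\gamma}\big)^{-1/\gamma}+O(\eps^3),
\]
with a constant depending only on $Q$.
\item[(iii)] If $A=\beta(1+\eta\cos r)(1+\eps\cos w)$ with $\beta>0$ and $\eta\in(0,1/2]$, then
\[
\bar A=\beta\big(1-\tfrac14\eps^2I_\eta(\beta)\big),
\]
where $I_\eta(\beta)>0$ does not depend on $\eps$. For every $K>1$ there are $\beta$ and $\eta$ with $I_\eta(K\beta)<I_\eta(\beta)$.
\end{itemize}
\end{proposition}

\begin{proof}
See Section \ref{sec:gauss}.
\end{proof}

Part (iii) is the amplification: multiplying the pattern by $K$ multiplies its effective value by more than $K$. The signs of the exponents $1$ and $-\gamma$ in (i) and (ii) keep the construction uniformly elliptic. Mixing a very small value into an arithmetic mean lowers two noise levels and hardly changes their ratio. Mixing a very large value into a mean with negative exponent raises them, again at almost no cost for the ratio.

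\section{Proofs}\label{sec:proofs}

In Sections \ref{sec:compact}, \ref{sec:hom} and \ref{sec:comparison} we write the arguments for $t_0=0$. They are the same for $t_0=T/2$.

\subsection{Fundamental limit properties}\label{sec:compact}

\begin{lemma}\label{lem:compact}
Let $(Y_n)$ be a bounded sequence of It\^o fields.
\begin{itemize}
\item[(i)] There is a limit point $Y$, and $\Phi(Y_n)\to\Phi(Y)$ along the corresponding subsequence.
\item[(ii)] Let $O\subseteq\R^2$ be open and $\ell:O\to\R$ continuous. Suppose that for all non-negative $\psi\in C_c((0,T)\times\Lambda\times O)$
\[
\int_0^T\!\!\int_\Lambda\psi(t,x,Z_n)\big(q_n-\ell(Z_n)\big)\,dx\,dt\ge o_\PP(1).
\]
Then every limit point satisfies $q\ge\ell(Z)$ almost everywhere on $\{Z\in O\}$. The same holds with both inequalities reversed.
\end{itemize}
\end{lemma}

\begin{proof}
(i). Tightness follows from \eqref{Hoelder} and weak-$*$ compactness. Let $(\zeta,\bar Y,q)$ be a limit in law and put
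\[
M_k(t)=\langle\bar Y(t),e_k\rangle+k^2\int_0^t\langle\bar Y(s),e_k\rangle\,ds .
\]
The processes $M_k$ and $M_kM_l-\int_0^\cdot\int_\Lambda e_ke_lq\,dx\,ds$ are continuous functionals of $(\bar Y,q)$. Their counterparts for $Y_n$ are martingales with uniformly bounded moments. So they are martingales for the filtration generated by all of $\zeta$ and the past of $(\bar Y,q)$. Lebesgue differentiation along squares lying in the past gives a predictable version of $q$. The $M_k$ define an orthogonal martingale measure with covariance $q\,dx\,dt$. Integrating $q^{-1/2}$ against it yields a cylindrical Brownian motion $W$ by L\'evy's theorem, and $\bar Y$ is the stochastic convolution of $\sqrt q\,dW$. The convergence of $\Phi$ follows from \eqref{Phi}.

(ii). Under weak-$*$ convergence of the initial values, their heat flows converge locally uniformly for $t>0$. The integral in (ii) therefore converges in law to the same expression in $(Z,q)$, which is thus almost surely non-negative. A countable family of functions $\psi(t,x,\xi)=\psi_1(t,x)\psi_2(\xi)$ gives the claim.
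\end{proof}

We next magnify the fields near a fixed point $(t,x)\in(0,T)\times\Lambda$. Put
\[
t_n=t-n^{-1},\qquad z^n=(t-n^{-4}s,\ x+n^{-2}y)\quad\text{for }z=(s,y)\in\bar\HH .
\]
Extend the noise independently to the whole line, and let $\tilde W$ be $n^3$ times its image under this change of variables. This is a white noise on $\HH$. Its filtration runs in the direction of decreasing $s$. Let $\varsigma_n(z)=\sqrt{q_n(z^n)}$ if $z^n\in(t_n,t]\times\Lambda$, and $\varsigma_n(z)=0$ otherwise.

\begin{lemma}\label{lem:zoom}
For a bounded sequence $(Y_n)$ there are $\F_{t_n}$-measurable variables $w_n$ such that, for every fixed $z$,
\[
nY_n(z^n)=U(z)+o_\PP(1),\qquad U(z):=w_n+\int_\HH p(z'-z)\varsigma_n(z')\,\tilde W(dz').
\]
\end{lemma}

\begin{proof}
Start the mild formula at $t_n$ and take $w_n=n(S(1/n)Y_n(t_n))(x)$. On $L^\infty$, the operators $\partial_xS(\tau)$ and $\partial_\tau S(\tau)$ have norms $O(\tau^{-1/2})$ and $O(\tau^{-1})$. So $n$ times the heat flow of $Y_n(t_n)$, evaluated at $z^n$, differs from $w_n$ by $O(n^{-1/2})\|Y_n(t_n)\|_\infty=o_\PP(1)$. For times up to $1/n$ and starting points near $x$, the Dirichlet heat kernel differs from $p$ by $O(e^{-cn})$. Replacing it by $p$ and rescaling gives the integral.
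\end{proof}

Write $R_n^{t,x}(z)=n^\nu\zeta(z^n)$ modulo $2\pi$. In case (A), $V$ is extended by zero to $t<0$ and $x\notin\Lambda$.

\begin{lemma}\label{lem:equi}
For every pattern, every $\xi$ and every rectangle $E\subseteq(0,T)\times\Lambda$,
\[
\iint_E\Psi(\xi,R_n^{t,x})\,dx\,dt\xrightarrow{\PP}|E|\,\bar A(\xi).
\]
\end{lemma}

\begin{proof}
In cases (T) and (S) we have $R_n^{t,x}=n^\nu\zeta(t,x)+\zeta^\circ$. The integrand is then a periodic function of $n^\nu\zeta(t,x)$ with mean $\bar A(\xi)$.

In case (A), the laws of $R_n^{t,x}$ are tight by \eqref{Hoelder}. The proof of Lemma \ref{lem:zoom} applies to $V$, with its own filtration and $q_n=1$. Given the past at $t_n$, the field $U$ is Gaussian. Its increments converge in law to those of $\zeta^\circ$, and the variance of $U(0)$ tends to infinity. Thus, for every integer $k\ne0$ and every finite linear combination $\Pi$ of increments, the conditional mean of $e^{i(kU(0)+\Pi)}$ tends to zero. So $R_n^{t,x}$ converges in law to $R^\circ$, asymptotically independently of the past at $t_n$. In particular, $R_n^{t,x}$ and $R_n^{t',x'}$ are asymptotically independent for $t'<t$. The integral therefore converges in $L^2(\PP)$.
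\end{proof}

\subsection{Approximation of the intensity}\label{sec:hom}

\begin{proposition}\label{prop:cell}
There are functions $\tau_Q$ with $\tau_Q(\eps)\to0$ as $\eps\to0$ such that the following holds under the assumptions of Theorem \ref{thm:hom}. Fix $(t,x)\in(0,T)\times\Lambda$ and a compact set $\mathcal K\subseteq O$, and put $\xi_n=Z_n(t_n,x)$. Then on the event $\{\xi_n\in\mathcal K\}$
\[
\big|\E[q_n(t,x)\mid\F_{t_n}]-\Psi(\xi_n,R_n^{t,x})\big|\le\eps^2\tau_Q(\eps)+o_\PP(1).
\]
\end{proposition}

\begin{proof}
We work on $\{\xi_n\in\mathcal K\}$. Write $\E'$ and $\|\cdot\|_2$ for the expectation and the $L^2$-norm conditional on $\F_{t_n}$. The constants in $\lesssim$ and $O(\cdot)$, and the constant $c>0$, depend only on $Q$. Terms $o_\PP(1)$ refer to $n\to\infty$ with everything else fixed. Those which depend on $z$ are uniformly bounded. By dominated convergence, they remain $o_\PP(1)$ after integration against a fixed integrable function. Only this step uses the global bound for $q_n$.

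The functions $g=a(\xi_n,R_n^{t,x}(\cdot))$ and $f=f(\xi_n,\cdot)$ are $\F_{t_n}$-measurable. For fixed $z$ we have $Z_n(z^n)-\xi_n=o_\PP(1)$. Lemma \ref{lem:zoom} therefore gives
\begin{equation}\label{frozen}
\big\|\varsigma_n(z)-\sqrt{g(z)(1+\eps f(U(z)))}\big\|_2=o_\PP(1),
\end{equation}
and in particular
\begin{equation}\label{q0}
\E'q_n(t,x)=g(0)\big(1+\eps\E'f(U(0))\big)+o_\PP(1).
\end{equation}
This finishes the proof for $\eps=0$. Let $\eps>0$ and $M=1/\eps$.

\emph{Step 1: linearisation.} For $s<M$ define
\[
G(z)=w_n+\int_{\{s'>M\}}p(z'-z)\varsigma_n(z')\tilde W(dz')+\int_{\{s'<M\}}p(z'-z)\sqrt{g(z')}\,\tilde W(dz').
\]
Let $\mathscr G=\F_{t-M/n^4}$. Given $\mathscr G$, the field $G$ is Gaussian. Since $\int_{\{s<M\}}p^2\,dz=\sqrt{M/(2\pi)}$, It\^o's isometry and \eqref{frozen} yield
\[
\|U(z)-G(z)\|_2\lesssim\eps M^{1/4}+o_\PP(1).
\]
Inserting this in \eqref{frozen}, we obtain for each such $z$
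\[
\big\|\varsigma_n(z)-\sqrt{g(z)}\big(1+\tfrac\eps2f(G(z))\big)\big\|_2\lesssim\eps^2M^{1/4}+o_\PP(1).
\]
With $\mathcal L=\int_{\{s<M\}}p\sqrt g\,f(G)\,d\tilde W$, a second use of the isometry shows
\[
\|U(0)-G(0)-\tfrac\eps2\mathcal L\|_2\lesssim\eps^2M^{1/2}+o_\PP(1).
\]
Taylor's formula now gives
\begin{equation}\label{Taylor}
\E'f(U(0))=\E'f(G(0))+\tfrac\eps2\E'[f'(G(0))\mathcal L]+O(\eps^{3/2})+o_\PP(1).
\end{equation}
Given $\mathscr G$, the variance of $G(0)$ is at least $c\sqrt M$. As $\hat f_0=0$, the first term on the right is $O(e^{-c\sqrt M/2})=O(\eps^{3/2})$.

\emph{Step 2: the first-order term.} We apply Gaussian integration by parts conditionally on $\mathscr G$. This is the identity $\E[F(\int h\,d\tilde W)\int H\,d\tilde W]=\E[F'(\int h\,d\tilde W)\int hH\,dz]$ for deterministic $h$ and adapted $H$, see \cite[Section 1.3]{Nu}. It gives
\begin{align}
\E'[f'(G(0))\mathcal L]&=\int_{\{s<M\}}p^2g\;\E'[f''(G(0))f(G(z))]\,dz\notag\\
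&=-\sum_{k,l\ne0}k^2\hat f_k\hat f_l\int_\HH p^2g\,\varphi_{kl}\,dz,\label{Fourier}
\end{align}
where $\varphi_{kl}(z)={\bf1}_{\{s<M\}}\E'e^{i(kG(0)+lG(z))}$. We compare $\varphi_{kl}$ with $\varphi^\infty_{kl}={\bf1}_{\{k+l=0\}}e^{-k^2D_g/2}$.

The noise in $\{s'<s\}$ enters $G(0)$ but not $G(z)$. Hence both $|\varphi_{kl}(z)|$ and $\varphi_{kl}^\infty(z)$ are at most $e^{-c\sqrt s}$. Now fix $k,l,z$ and let $M>s$.

If $k+l\ne0$, write $kG(0)+lG(z)=(k+l)G(0)+l(G(z)-G(0))$. Given $\mathscr G$, its standard deviation is at least $cM^{1/4}-|l|\sqrt{QD(z)}$, which tends to infinity with $M$.

If $k+l=0$, put $\delta_M(z)=\int_{\{s'>M\}}(p(z')-p(z'-z))^2dz'$, which tends to zero as $M\to\infty$. By \eqref{frozen}, the $\mathscr G$-measurable part of $G(0)-G(z)$ has squared norm at most $2Q\delta_M(z)+o_\PP(1)$. Given $\mathscr G$, the other part is centred Gaussian, with variance between $D_g(z)-Q\delta_M(z)$ and $D_g(z)$.

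In both cases
\[
|\varphi_{kl}(z)-\varphi_{kl}^\infty(z)|\le\min\big(\rho_M(k,l,z)+o_\PP(1),\ 2e^{-c\sqrt s}\big),
\]
where $\rho_M(k,l,z)$ is deterministic, depends otherwise only on $Q$, and tends to zero as $M\to\infty$. For $M\le s$ the same bound holds with $\rho_M=2$. We have $|\hat f_k|\le Qk^{-4}$, and $p^2e^{-c\sqrt s}$ is integrable. By dominated convergence, replacing $\varphi_{kl}$ by $\varphi^\infty_{kl}$ in \eqref{Fourier} causes an error of at most $\tilde\tau_Q(\eps)+o_\PP(1)$, where $\tilde\tau_Q(\eps)\to0$ as $\eps\to0$. Insert the result in \eqref{Taylor} and \eqref{q0} and compare with \eqref{Psi}. The claim follows with $\tau_Q(\eps)=C_Q(\sqrt\eps+\tilde\tau_Q(\eps))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
Take $\psi$ as in Lemma \ref{lem:compact}(ii). Put $\xi_n(t,x)=Z_n(t-1/n,x)$ and $\psi_n=\psi(t,x,\xi_n(t,x))$. By \eqref{Hoelder}, the fields $Z_n$ are equicontinuous in probability for $t$ bounded away from zero. So we may replace $Z_n$ by $\xi_n$ in $\psi$ and in $\bar A$.

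The bounded variables $\psi_n(t,x)\big(q_n(t,x)-\E[q_n(t,x)\mid\F_{t-1/n}]\big)$ are orthogonal at times more than $1/n$ apart. Their integral thus has second moment $O(1/n)$. Proposition \ref{prop:cell} and dominated convergence give
\[
\Big|\iint\psi_n\big(q_n-\Psi(\xi_n,R_n^{t,x})\big)\,dx\,dt\Big|\le\eps^2\tau_Q(\eps)\iint\psi_n\,dx\,dt+o_\PP(1).
\]
Finally, $\iint\psi_n(\Psi(\xi_n,R_n^{t,x})-\bar A(\xi_n))\,dx\,dt=o_\PP(1)$. To see this, divide the domain into small rectangles. On each of them approximate $\psi_n$ by a constant and $\xi_n$ by a point of a fixed finite net, and apply Lemma \ref{lem:equi}. The approximation error is small because $\Psi$ is continuous in $\xi$ uniformly in $R$. We conclude by Lemma \ref{lem:compact}(ii) with $\ell=\bar A\mp\eps^2\tau_Q(\eps)$.
\end{proof}

\subsection{Asymptotics of the effective value}\label{sec:gauss}

\begin{proof}[Proof of Proposition \ref{prop:rules}]
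Part (i) holds because $R^\circ(0)$ is uniform.

(ii). Put $d(x)=\frac12\E|x+\sqrt2N|$, so that $D(s,y)=\sqrt s\,d(y/\sqrt s)$. The measure
\[
\mathcal P_\beta(dz)=\beta\,p(z)^2e^{-\beta D(z)/2}\,dz
\]
is the image of $\mathcal P_1$ under $(s,y)\mapsto(s/\beta^2,y/\beta)$. Its mass is therefore $I_0$ for every $\beta>0$. By \eqref{kernel} and Jensen's inequality,
\[
I_0=\E\int_0^\infty\frac{e^{-\sqrt s\,d(N)/2}}{\sqrt{8\pi s}}\,ds=\sqrt{\frac2\pi}\;\E\frac1{d(N)}\ge\frac{\sqrt{2/\pi}}{\frac12\E|\sqrt3N|}=\frac2{\sqrt3}.
\]
If $a$ does not depend on $r$, then \eqref{Psi} and Parseval's identity give $\bar A=a(1-\frac12\eps^2I_0\av f^2)$. By Taylor's formula, $(\av(1+\eps f)^{-\gamma})^{-1/\gamma}=1-\frac12\eps^2(\gamma+1)\av f^2+O(\eps^3)$. This proves (ii).

(iii). Put $\Xi=\cos R^\circ$. The formula for $\bar A$ follows from \eqref{Psi} with
\[
I_\eta(\beta)=\int_\HH\E\big[(1+\eta\Xi(0))(1+\eta\Xi(z))e^{-\eta\beta D_\Xi(z)/2}\big]\,\mathcal P_\beta(dz).
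\]
The field $\Xi$ is centred with $\E\,\Xi(z)\Xi(z')=\frac12C(z-z')$, where in the three cases
\[
C(s,y)=\cos s,\qquad C(s,y)=\cos y,\qquad C(s,y)=e^{-D(|s|,y)/2}.
\]
Since $|D_\Xi|\le D$, we may expand in $\eta$ under the integral. This yields
\begin{equation}\label{expansion}
I_\eta(\beta)=I_0+\eta^2\beta\Big(\frac{J_1(\beta)}2-\frac{J_2(\beta)}2+\frac{\beta J_3(\beta)}8\Big)+O(\eta^3)
\end{equation}
with
\[
J_1=\int p^2e^{-\beta D/2}C\,dz,\quad J_2=\int\E\big[(\Xi(0)+\Xi)D_\Xi\big]\,d\mathcal P_\beta,\quad J_3=\int\E D_\Xi^2\,d\mathcal P_\beta .
\]
We determine the behaviour of these terms as $\beta\to0$.

Write $C(z)=\int e^{i\omega\cdot z}\mu(d\omega)$ with a symmetric probability measure $\mu$, and put $\lambda=\omega_2^2/2-i\omega_1$. Then $\int|\lambda|^{-1}d\mu<\infty$. This is clear in cases (T) and (S). In case (A), $C$ is integrable, so $\mu$ has a bounded density, and $|\lambda|^{-1}$ is locally integrable. As $\operatorname{Re}\lambda\ge0$, the number
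\[
c_\zeta=\int(8\lambda)^{-1/2}\mu(d\omega)
\]
is real and positive. By \eqref{kernel}, for $\delta>0$,
\begin{equation}\label{Abel}
\int_\HH e^{-\delta s}p(z)^2e^{i\omega\cdot z}dz=(8(\lambda+\delta))^{-1/2}.
\end{equation}

\emph{The term $J_1$.} Integrate first in $y$. We claim that the remaining integral over $s$ converges uniformly in $\beta$.
\begin{itemize}
\item In case (T) its integrand is $\cos s$ times a decreasing function bounded by $s^{-1/2}$, so Dirichlet's test applies.
\item In case (S) the integrand is $(8\pi s)^{-1/2}\E[e^{-\beta\sqrt s\,d(N)/2}\cos(\sqrt sN)]$. We have $\inf d>0$, and $d',d''$ are bounded. So the second derivative of $x\mapsto e^{-x^2/2-\theta d(x)}$ is bounded in $L^1$, uniformly in $\theta\ge0$. Two integrations by parts bound the integrand by a multiple of $s^{-3/2}$.
\item In case (A) the function $p^2C$ is integrable.
\end{itemize}
Thus $J_1\to\int_0^\infty\int_\R p^2C\,dy\,ds$. This limit equals $c_\zeta$, as is seen by integrating \eqref{Abel} against $\mu$ and letting $\delta\to0$.

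\emph{The terms $J_2$ and $J_3$.} Let $D^\omega$ denote $D_g$ for $g(z)=e^{i\omega\cdot z}$. Insert a factor $e^{-\delta s'}$ in its definition, expand the square, and let $\delta\to0$. Using \eqref{Abel} for the two squares and the spatial Fourier transform for the mixed term, we find
\[
D^\omega(z)=\frac{1+e^{i\omega\cdot z}}{(8\lambda)^{1/2}}-2\kappa^\omega(z),\qquad
\kappa^\omega(z)=\frac{e^{i\omega\cdot z}}{2\pi}\int_\R\frac{e^{-sk^2+iky}}{2(k+\omega_2/2)^2+\lambda}\,dk .
\]
The denominator has modulus at least $(2(k+\omega_2/2)^2+|\lambda|)/\sqrt2$. Hence $|\kappa^\omega|\lesssim|\lambda|^{-1/2}$, and $\sup_y|\kappa^\omega(s,y)|\to0$ as $s\to\infty$. It follows that $\E D_\Xi^2=\frac12\int|D^\omega|^2d\mu$ is bounded, and so is $J_3$. Moreover,
\begin{align*}
\E\big[(\Xi(0)+\Xi(z))D_\Xi(z)\big]&=\frac12\int(1+e^{-i\omega\cdot z})D^\omega(z)\,\mu(d\omega)\\
&=\int\Big(\frac{1+\cos(\omega\cdot z)}{(8\lambda)^{1/2}}-(1+e^{-i\omega\cdot z})\kappa^\omega(z)\Big)\mu(d\omega).
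\end{align*}
Recall that $\mathcal P_\beta$ is a dilation of the absolutely continuous finite measure $\mathcal P_1$. For $\omega\ne0$, we thus have $\int|\kappa^\omega|\,d\mathcal P_\beta\to0$, and $\int\cos(\omega\cdot z)\,\mathcal P_\beta(dz)\to0$ by the Riemann--Lebesgue lemma. Dominated convergence in $\omega$ gives $J_2\to I_0c_\zeta$.

Altogether, the coefficient of $\eta^2$ in \eqref{expansion} equals $-\frac12\gamma c_\zeta\beta+o(\beta)$. For small $\beta$ it is strictly smaller at $K\beta$ than at $\beta$. Fix such a $\beta$ and then take $\eta$ small.
\end{proof}

\subsection{Refinement of the coefficients}

The next lemma inserts a pattern into a regular coefficient. The condition on $\partial O$ leaves room for a cut-off.

\begin{lemma}\label{lem:insert}
Let $O$ be bounded and open, $b$ regular, and $A$ a pattern with parameters $(Q,\eps)$.
\begin{itemize}
\item[(i)] If $b\le\bar A-\eps^2\tau_Q(\eps)$ on $O$ and $b<\inf A$ on $\partial O$, there are regular $b_n$ with $b_n\le A_n$ on $O$ and $\liminf_n\Phi_*(b_n)\ge\Phi_*(b)$.
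\item[(ii)] If $b\ge\bar A+\eps^2\tau_Q(\eps)$ on $O$ and $b>\sup A$ on $\partial O$, there are regular $b_n$ with $b_n\ge A_n$ on $O$ and $\limsup_n\Phi^*(b_n)\le\Phi^*(b)$.
\end{itemize}
In both cases $b_n$ lies between $b$ and $A_n$, and $b_n=b$ outside $O$.
\end{lemma}

\begin{proof}
We prove (i), the proof of (ii) being symmetric. The set $\mathcal K=\{\xi\in\bar O:b(\xi)\ge\inf A\}$ is a compact subset of $O$. Choose $\chi\in C_c^\infty(O;[0,1])$ equal to one on an open set $O'\supseteq\mathcal K$, and put $b_n=\chi A_n+(1-\chi)b$. Then $b_n=A_n$ on $O'$, $b_n\le A_n$ on $O$, and $b_n\ge b$ outside $\mathcal K$.

Choose initial data with $\Phi(X^{b_n})\le\Phi_*(b_n)+1/n$. Pass to a subsequence realising the lower limit, and then to a limit point $Y$. Its initial value is bounded by $B$. We have $q\ge b(Z)$ on $\{Z\in O'\}$ by Theorem \ref{thm:hom}, and on $\{Z\notin\mathcal K\}$ by Lemma \ref{lem:compact}(ii). So $q\ge b(Z)$ almost everywhere. Theorem \ref{thm:comp} below gives $\Phi(Y)\ge\Phi_*(b)$, and Lemma \ref{lem:compact}(i) concludes.
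\end{proof}

We now fix the constants of the construction. None of them depends on $B$.

By Proposition \ref{prop:rules}(iii) there are $\eta$, $\beta^-$ and $\beta^+=K\beta^-$ with $I_\eta(\beta^+)<I_\eta(\beta^-)$. Fix $Q_0\ge1$ with $Q_0^{-1}\le\beta^\pm(1+\eta\cos r)\le Q_0$. For a sufficiently small $\eps_0\in(0,1/(2Q_0)]$, the numbers
\begin{equation}\label{alpha}
\alpha^\pm=\beta^\pm\big(1-\tfrac14\eps_0^2I_\eta(\beta^\pm)\big)\mp\eps_0^2\tau_{Q_0}(\eps_0)
\end{equation}
are positive and satisfy $\alpha^+/\alpha^->K$. We can therefore choose $m^\pm>0$ with
\[
m^+>2\pi\beta^+,\qquad m^-<2\pi\beta^-,\qquad m^+/m^-<\alpha^+/\alpha^- .
\]
Next choose $0<L<\min(\alpha^-,\beta^-/4,m^-)$ so small that
\begin{equation}\label{L}
m^+-L>2\pi\beta^+,\qquad m^-+8\pi L<2\pi\beta^- .
\end{equation}
Pick $\varrho\in(m^+/\alpha^+,m^-/\alpha^-)$. Since $m^+>\beta^+>\alpha^+$, we have $\varrho>1$. So there is $s_0\in\R$ with $\PP(N>s_0)=\varrho^{-\gamma}$. Let
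\[
h^\pm=\alpha^\pm{\bf1}_{(s_0,\infty)}+H{\bf1}_{(-\infty,s_0]}.
\]
Because $\gamma>0$, we have $(\E h^\pm(N)^{-\gamma})^{-1/\gamma}\to\varrho\alpha^\pm$ as $H\to\infty$. Fix $H>m^+$ so large that
\begin{equation}\label{H}
\big(\E h^+(N)^{-\gamma}\big)^{-1/\gamma}>m^+,\qquad\big(\E h^-(N)^{-\gamma}\big)^{-1/\gamma}<m^- .
\end{equation}
Finally, fix $\phi^->\alpha^-$ and $\phi^+<\alpha^+$ with $\phi^+>K\phi^-$.

\begin{definition}
Let $O\subseteq\R^2$ be non-empty, bounded and open, and let $b^\pm$ be regular with values in $[L/2,2H]$. The triple $(O,b^-,b^+)$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] $b^+\le b^-$ outside $O$;
\item[(A2)] $b^+<L$ and $b^->H$ on $\partial O$;
\item[(A3)] $\Phi_*(b^+)>\phi^+$ and $\Phi^*(b^-)<\phi^-$.
\end{itemize}
It has \emph{type} $(\ell^-,\ell^+)$, for two functions $\ell^\pm$, if $b^-\ge\ell^-$ and $b^+\le\ell^+$ on $O$.
\end{definition}

Thus $b^+$ produces the higher noise level, although it exceeds $b^-$ only inside $O$. By Theorem \ref{thm:comp}, (A1) and (A3) already force $O$ to be non-empty. The following proposition shrinks $O$ and keeps the type.

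\begin{proposition}\label{prop:refine}
For every admissible triple $(O,b^-,b^+)$ of type $(\alpha^-,\alpha^+)$ there is an admissible triple $(\tilde O,\tilde b^-,\tilde b^+)$ of the same type with
\[
\tilde O\subseteq O,\qquad\tilde b^\pm=b^\pm\text{ outside }O,\qquad\big|\pr\overline{\tilde O}\big|\le\tfrac12\big|\pr\bar O\big| .
\]
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:insert} finitely many times, part (i) to $b^+$ and part (ii) to $b^-$. Each time we use the same $n$ for both, so large that the strict inequalities (A3) persist. The new coefficients are again called $b^\pm$. All patterns will take values in $[L/2,2H]$, so the range of $b^\pm$ is preserved.

\emph{Step 1: amplification.} Insert the patterns $\beta^\pm(1+\eta\cos r)(1+\eps_0\cos w)$ on $O$. They take values in $[\beta^-/4,9\beta^+/4]\subseteq(L,H)$. The assumptions of Lemma \ref{lem:insert} hold by \eqref{alpha} and (A2). We obtain an admissible triple of type $(\beta^-G,\beta^+G)$, where
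\[
G(v,u)=(1+\eta\cos(n^\nu v))(1+\eps_0\cos(nu))\in[\tfrac14,\tfrac94]
\]
is from now on a fixed smooth function.

\emph{Step 2: mixing with the value $L$.} Choose $c,C$ with
\begin{equation}\label{cC}
\max_{\partial O}b^+<c<L,\qquad H<C<\min_{\partial O}b^- .
\end{equation}
Let $k^\pm$ equal $m^\pm$ on $(-\frac12,\frac12)$ and $L$ elsewhere. Choose smooth functions $F^\pm:\R\to[c,C]$, equal to $L$ outside $[-1,1]$, with
\[
F^+\le k^+,\quad F^+(\pm\tfrac12)=c,\qquad F^-\ge k^-,\quad F^-(\pm\tfrac12)=C .
\]
Then $A^\pm(\xi,r)=F^\pm(r/G(\xi))$, $r\in[-\pi,\pi]$, defines patterns with $\eps=0$. By Proposition \ref{prop:rules}(i),
\[
\bar A^\pm=L+\frac G{2\pi}\int_\R(F^\pm(r)-L)\,dr .
\]
Take $F^\pm$ sufficiently close to $k^\pm$ in $L^1$. Then \eqref{L} and $L\le4LG$ give $\bar A^+\ge\beta^+G$ and $\bar A^-\le\beta^-G$. Insert these patterns on $O$, with a new large $n$, and put
\[
O_1=\{(v,u)\in O:\dist(n^\nu v,2\pi\mathbb Z)<G(v,u)/2\}.
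\]
On $O\setminus O_1$ we have $b^+\le L\le b^-$. On $\partial O_1\cap O$ we have $b^+\le c$ and $b^-\ge C$. So $(O_1,b^-,b^+)$ is admissible of type $(m^-,m^+)$. Moreover,
\[
\pr\bar O_1\subseteq\pr\bar O\cap\{v:\dist(n^\nu v,2\pi\mathbb Z)\le9/8\}.
\]
The measure of the set on the right tends to $\frac9{8\pi}|\pr\bar O|$. For large $n$ it is at most $\frac12|\pr\bar O|$.

\emph{Step 3: mixing with the value $H$.} Proposition \ref{prop:rules}(ii) only covers small oscillations, so we proceed in many small steps. Choose new constants $c,C$ satisfying \eqref{cC} for $O_1$. Choose smooth functions $F^\pm:\R\to[c,C]$, equal to $h^\pm$ outside a small interval around $s_0$, with
\[
F^+\le h^+,\quad F^+(s_0)=c,\qquad F^-\ge h^-,\quad F^-(s_0)=C .
\]
If this interval is small enough, \eqref{H} remains true for $F^\pm$ in place of $h^\pm$.

Let $J$ be a large integer, $\eps=\sqrt{2/J}$, and let $\Theta_1,\dots,\Theta_J$ be independent and uniform on $\T$. Define
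\[
F_j^\pm(s)=\Big(\E F^\pm\Big(s+\eps\sum_{i=j+1}^J\cos\Theta_i\Big)^{-\gamma}\Big)^{-1/\gamma},\qquad0\le j\le J .
\]
These functions take values in $[c,C]$, and each of their derivatives is bounded uniformly in $j$ and $J$. We have $F_J^\pm=F^\pm$, and $F_j^\pm(s)$ is the mean with exponent $-\gamma$ of $w\mapsto F_{j+1}^\pm(s+\eps\cos w)$. By the central limit theorem, $F_0^\pm(0)\to(\E F^\pm(N)^{-\gamma})^{-1/\gamma}$ as $J\to\infty$.

For $\rho\in[\frac12,2]$ and any smooth function $\mathcal S$ on $\R$, consider
\[
A^\pm((v,u),w)=\rho F_{j+1}^\pm(\mathcal S(u)+\eps\cos w).
\]
Taking for $a$ its mean over $w$, we see that for large $J$ this is a pattern with parameters $(Q,\eps)$, where $Q$ does not depend on $j,J,\rho,\mathcal S$. Proposition \ref{prop:rules}(ii) shows that
\begin{equation}\label{smallstep}
|\bar A^\pm-\rho F_j^\pm(\mathcal S)|+\eps^2\tau_Q(\eps)\le\delta_J\,\rho F_j^\pm(\mathcal S),
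\end{equation}
with $\delta_J\lesssim\eps^3+\eps^2\tau_Q(\eps)$. In particular $J\delta_J\to0$. Put $\rho_j^\pm=(1\mp\delta_J)^{J-j}$. Fix $J$ so large that all $\rho_j^\pm$ lie in $[\frac12,2]$ and
\[
\rho_0^+F_0^+(0)\ge m^+,\quad\rho_0^-F_0^-(0)\le m^-,\quad\rho_0^+c>\max_{\partial O_1}b^+,\quad\rho_0^-C<\min_{\partial O_1}b^- .
\]

With $\mathcal S_0=0$, our triple has type $(\rho_0^-F_0^-(\mathcal S_0),\rho_0^+F_0^+(\mathcal S_0))$. Suppose that it has type $(\rho_j^-F_j^-(\mathcal S_j),\rho_j^+F_j^+(\mathcal S_j))$ for some $j<J$. By \eqref{smallstep} we can insert the patterns $\rho_{j+1}^\pm F_{j+1}^\pm(\math S_j(u)+\eps\cos w)$ on $O_1$. This gives the corresponding type for $j+1$, with $\mathcal S_{j+1}(u)=\mathcal S_j(u)+\eps\cos(n_{j+1}u)$ for some large $n_{j+1}$. After $J$ steps,
\[
b^+\le F^+(\mathcal S_J(u)),\qquad b^-\ge F^-(\mathcal S_J(u))\qquad\text{on }O_1 .
\]
Put $\tilde O=\{(v,u)\in O_1:\mathcal S_J(u)>s_0\}$. On $\tilde O$ we have $b^+\le\alpha^+$ and $b^-\ge\alpha^-$. On $O_1\setminus\tilde O$ we have $b^+\le H\le b^-$. On $\partial\tilde O\cap O_1$ we have $b^+\le c$ and $b^-\ge C$. Hence $(\tilde O,b^-,b^+)$ has all the required properties.
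\end{proof}

\subsection{Proof of the main theorem}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{Hoelder} and Kolmogorov's criterion we may enlarge $B$ so that
\begin{equation}\label{B}
\PP\big(\|\bar Y(T/2)\|_\infty\le B\big)\ge\tfrac12
\end{equation}
for every It\^o field with intensity at most $2H$.

\emph{The coefficient.} Let $O_0=(-k-1,k+1)^2$ and let $\chi\in C_c^\infty(O_0;[0,1])$ equal one on $[-k,k]^2$. Put
\[
b_0^+=\chi\alpha^++(1-\chi)L/2,\qquad b_0^-=\chi\alpha^-+(1-\chi)2H .
\]
For the corresponding solutions, the probability that $(\zeta,X)(t,x)\notin[-k,k]^2$ tends to zero as $k\to\infty$, uniformly in $(t,x)$ and in $\|X_0\|_\infty\le B$. By \eqref{Phi}, the triple $(O_0,b_0^-,b_0^+)$ is admissible of type $(\alpha^-,\alpha^+)$ for large $k$.

Iterating Proposition \ref{prop:refine} gives admissible triples $(O_j,b_j^-,b_j^+)$. The compact set $\Sigma=\bigcap_j\bar O_j$ satisfies $|\pr\Sigma|=0$. Define
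\[
\sigma^2=b_j^+\ \text{ outside }\bar O_j,\qquad\sigma^2=L\ \text{ on }\Sigma .
\]
This is consistent, since $b_{j+1}^+=b_j^+$ outside $O_j$. The function $\sigma^2$ takes values in $[L/2,2H]$, is smooth outside $\Sigma$, and is constant outside $O_0$.

By (A2), the set $\{\xi\in\bar O_j:b_j^+\ge b_j^-\}$ is a compact subset of $O_j$. Let $\chi_j\in C_c^\infty(O_j;[0,1])$ equal one on it, and put
\[
a_j^+=b_j^+,\qquad a_j^-=(1-\chi_j)b_j^++\chi_jL/2,\qquad\sigma_j^\pm=(a_j^\pm)^{1/2}.
\]
Both $a_j^+$ and $a_j^-$ are regular and equal $\sigma^2$ outside $\bar O_j$. By (A1), $a_j^-\le\min(b_j^+,b_j^-)$. So (A3) and Theorem \ref{thm:comp} yield
\begin{equation}\label{gap}
\Phi_*(a_j^+)>\phi^+,\qquad\Phi^*(a_j^-)<\phi^-\qquad\text{for all }j.
\end{equation}

\emph{Part (i).} Start $X^{a_j^\pm}$ from $X_0$ at time zero and let $X^\pm$ be limit points, with intensities $q^\pm$. Apply Lemma \ref{lem:compact}(ii) on each open set $\R^2\setminus\bar O_j$. It shows that $q^\pm=\sigma^2(\zeta,X^\pm)$ almost everywhere on $\{(\zeta,X^\pm)\notin\Sigma\}$. The complement lies in $\{\zeta\in\pr\Sigma\}$, which is a null set for $\PP\otimes dt\,dx$. In case (A) this holds because $V(t,x)$ has a density. So $X^\pm$ satisfy \eqref{SPDE}.

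In case (A) it remains to return to a filtration in which $W'$ is a Brownian motion. The coordinates of $W'$ are continuous adapted functionals of $V$. For the approximating solutions, the past of $(V,X)$ is independent of the future increments of $W'$, and this passes to the limit. The process $W$ is adapted to $(V,X^\pm)$, and it is a Brownian motion in a larger filtration in which $W'$ is known from the start. Hence $(W,W')$ is a pair of independent cylindrical Brownian motions for the filtration of $(V,X^\pm)$.

By \eqref{gap} and Lemma \ref{lem:compact}(i),
\[
\Phi(X^+)\ge\phi^+>K\phi^-\ge K\Phi(X^-),
\]
which proves (i) and the last assertion of the theorem.

\emph{Part (ii).} Let $\zeta$ be deterministic and $X_0\in L^\infty(\Lambda)$ arbitrary. Let $X_j^\pm$ be the strong solution with coefficient $\sigma_j^-$ on $[0,T/2]$ and $\sigma_j^\pm$ on $(T/2,T]$. As before, limit points of both sequences solve \eqref{SPDE}. On $[0,T/2]$ the two fields coincide. Denote their common intensity by $q_j$, and let $E_j=\{\|X_j^\pm(T/2)\|_\infty\le B\}$.

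By Girsanov's theorem,
\[
\widehat W=W+\frac2T\int_0^\cdot q_j(t)^{-1/2}S(t)X_0\,dt
\]
is a cylindrical Brownian motion on $[0,T/2]$ under a measure $\widehat\PP_j$. The drift is uniformly bounded, so $\E(d\widehat\PP_j/d\PP)^2\le C_0$ with $C_0$ independent of $j$. The semigroup property gives $X_j^\pm(T/2)=\int_0^{T/2}S(T/2-t)\sqrt{q_j(t)}\,d\widehat W(t)$. Hence $\widehat\PP_j(E_j)\ge1/2$ by \eqref{B}, and $\PP(E_j)\ge1/(4C_0)$ by the Cauchy--Schwarz inequality.

Given $\F_{T/2}$, the variables $\langle X_j^\pm(T),e_1\rangle$ have the same mean. Their conditional variances are ordered by Theorem \ref{thm:comp}, since $a_j^-\le a_j^+$. On $E_j$ we can use \eqref{gap} with $t_0=T/2$. Therefore
\[
\Var\langle X_j^+(T),e_1\rangle-\Var\langle X_j^-(T),e_1\rangle\ge\frac{\phi^+-\phi^-}{4C_0}\int_{T/2}^Te^{-2(T-t)}dt .
\]
The bound is positive and independent of $j$, so the limit points have different laws.
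\end{proof}

\section{A comparison theorem for It\^o fields}\label{sec:comparison}

Cox, Fleischmann and Greven \cite{CFG} showed that interacting diffusions preserve the class of functions whose second partial derivatives are all non-negative. They deduced a comparison between different noise coefficients. Joseph, Khoshnevisan and Mueller \cite{JKM} transferred it to moments of stochastic heat equations with Lipschitz coefficients by lattice approximation; see also \cite{Gy} for such approximations. We follow this route, with one of the two solutions replaced by a general It\^o field. The proof does not use Sections \ref{sec:main} and \ref{sec:proofs}.

\begin{theorem}\label{thm:comp}
Let $b$ be regular, let $Y$ be an It\^o field with intensity $q$, and let $X^b$ have the same initial data. If $q\ge b(\zeta,Y)$ almost everywhere, then $\Phi(Y)\ge\Phi(X^b)$. If $q\le b(\zeta,Y)$ almost everywhere, then $\Phi(Y)\le\Phi(X^b)$.
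\end{theorem}

\begin{proof}
We prove the first assertion. For the second, replace the maximum below by a minimum. Since the means agree, it suffices to compare second moments.

\emph{Step 1: discretisation.} Divide $\Lambda$ into $m$ intervals $\Lambda_i$ of length $h=\pi/m$ with midpoints $x_i$, and identify $\R^m$ with the corresponding step functions. Let
\[
(\mathsf Au)_i=h^{-2}(u_{i+1}-2u_i+u_{i-1}),\qquad u_0=-u_1,\quad u_{m+1}=-u_m .
\]
The off-diagonal entries of $\mathsf A$ are non-negative. Its normalised eigenvectors $e_k^h$, $k\le m$, are multiples of $(\sin kx_i)_i$. They are uniformly bounded and converge to $e_k$. Its eigenvalues $-4h^{-2}\sin^2(kh/2)$ are at most $-4k^2/\pi^2$ and converge to $-k^2$.

Let $S_h(t)$ be $e^{t\mathsf A}$ composed with the projection onto step functions, and let $\mathsf M_f$ denote multiplication by $f$. The facts just listed give the Hilbert--Schmidt bounds
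\begin{equation}\label{HS}
\|S_h(t)\mathsf M_f\|_{HS}^2\lesssim t^{-1/2}\|f\|^2,\qquad\int_0^T\|S_h(t)-S(t)\|_{HS}^2\,dt\to0 .
\end{equation}
For $x\in\Lambda_i$ put
\[
\rho_h(t,x,u)=\sqrt{b(\zeta(t,x_i),u)},\qquad G_h(t,x,u)=\max\big(\sqrt{q(t,x)},\rho_h(t,x,u)\big).
\]
Both functions are predictable, bounded and uniformly Lipschitz in $u$. Let $Y^h$ solve the finite-dimensional equation
\[
Y^h(t)=S_h(t)X_0+\int_0^tS_h(t-s)G_h(s,\cdot,Y^h(s))\,dW(s),
\]
and define $X^h$ in the same way with $\rho_h$ in place of $G_h$.

By assumption $\sqrt q=\max(\sqrt q,\sqrt{b(\zeta,Y)})$. Hence $|G_h(t,x,Y^h)-\sqrt q|\lesssim|Y^h-Y|+r_h$, where the random variables $r_h$ are bounded and tend to zero by continuity of $\zeta$. It\^o's isometry and \eqref{HS} yield
\[
\E\|Y^h(t)-Y(t)\|^2\lesssim\delta_h(t)+\int_0^t(t-s)^{-1/2}\,\E\|Y^h(s)-Y(s)\|^2\,ds,
\]
where $\delta_h(t)\to0$ for every $t>0$. The left side is uniformly bounded. Taking upper limits and applying Gronwall's lemma gives $\E\|Y^h(T)-Y(T)\|^2\to0$. In the same way, $\E\|X^h(T)-X^b(T)\|^2\to0$.

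The coordinates of $Y^h$ satisfy $dY_i^h=(\mathsf AY^h)_i\,dt+dM_i$ with orthogonal martingales $M_i$, and
\begin{equation}\label{bracket}
d\langle M_i\rangle_t\ge a_i(t,Y_i^h(t))\,dt,\qquad a_i(t,\cdot):=h^{-1}b(\zeta(t,x_i),\cdot).
\end{equation}
For $X^h$ the same holds with equality.

\emph{Step 2: the sign of the second derivatives.} Fix $h$ and condition on $\zeta$. Then $X^h$ is a diffusion with generator $\mathscr L=\frac12\sum_ia_i(t,u_i)\partial_i^2+\sum_i(\mathsf Au)_i\partial_i$. Let $\mathcal V(t,u)$ be the mean of $\langle X^h(T),e_1\rangle^2$ when $X^h$ starts from $u$ at time $t$. It solves $(\partial_t+\mathscr L)\mathcal V=0$.

By It\^o's isometry, $\mathcal V$ is the square of a linear function of $u$ plus a weighted time integral of means of the bounded smooth functions $a_i$. Differentiability of the diffusion in its starting point shows that $\mathcal V$ is smooth in $u$, with bounded derivatives of order two and higher. Differentiating the equation twice, we find for $\Gamma_{ij}=\partial_i\partial_j\mathcal V$
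\[
\Big(\partial_t+\mathscr L+\tfrac12a_i'\partial_i+\tfrac12a_j'\partial_j+c_{ij}\Big)\Gamma_{ij}+\sum_{k\ne i}\mathsf A_{ki}\Gamma_{kj}+\sum_{k\ne j}\mathsf A_{kj}\Gamma_{ik}=0,
\]
where $c_{ij}=\mathsf A_{ii}+\mathsf A_{jj}+\frac12{\bf1}_{\{i=j\}}a_i''$ is bounded. The terminal values $\Gamma_{ij}(T)=2\int_{\Lambda_i}e_1\int_{\Lambda_j}e_1$ are non-negative, and so are the coefficients in the two sums. The Feynman--Kac formula therefore shows that $\Gamma_-(t)=\sup_{i,j,u}\max(-\Gamma_{ij}(t,u),0)$ satisfies $\Gamma_-(t)\le C_h\int_t^T\Gamma_-(s)\,ds$. Hence $\Gamma_{ij}\ge0$.

\emph{Step 3: conclusion.} It\^o's formula and \eqref{bracket} give
\begin{align*}
&\E\langle Y^h(T),e_1\rangle^2-\E\langle X^h(T),e_1\rangle^2\\
&\qquad=\frac12\sum_i\E\int_0^T\Gamma_{ii}(t,Y^h(t))\big(d\langle M_i\rangle_t-a_i(t,Y_i^h(t))\,dt\big)\ge0 .
\end{align*}
Letting $h\to0$ completes the proof.
\end{proof}

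\end{document}
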